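\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathsf K}
\newcommand{\F}{\mathcal F}
\newcommand{\Fb}{\overline{\mathcal F}}
\newcommand{\CC}{\mathcal C}
\newcommand{\Cb}{\overline{\mathcal C}}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\g}{\mathfrak g_{p_+,p_-}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\FP}{\operatorname{FPdim}}
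\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\ev}{\mathrm{ev}}

\title{The Kazhdan--Lusztig correspondence and the module category of the triplet $W$-algebra $\mathcal W_{p_+,p_-}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the module category of the triplet $W$-algebra $\W_{p_+,p_-}$, divided by the minimal Virasoro modules, is a modular tensor category, and that it is ribbon equivalent to the module category of a quasi-Hopf form of the quantum group $\g$. Combining this equivalence with Nakano's description of the projective covers, we present every block of the undivided category by a quiver with relations. All thick blocks are governed by one symmetric algebra of dimension $83$. We also prove the conjecture of McRae and Sopin that the Virasoro modules which induce to $\W_{p_+,p_-}$-modules form a category with enough projectives.
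\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The triplet $W$-algebra $\W_{p_+,p_-}$, attached to coprime integers $p_->p_+\geq2$, was defined by Feigin, Gainutdinov, Semikhatov and Tipunin \cite{FGST1} as a logarithmic extension of a Virasoro minimal model. It is $C_2$-cofinite, and its simple modules are the minimal Virasoro modules $L(h_{r,s})$ together with $2p_+p_-$ further modules $\X^\pm_{r,s}$ \cite{AM1,AM2,TW}. In \cite{FGST2} a quantum group $\g$ with $2p_+p_-$ simple modules was proposed as its Kazhdan--Lusztig dual. For the triplet algebra $\W_p$ the analogous proposal is now a theorem, both for abelian categories \cite{NT} and for ribbon categories \cite{GN,CLR}. For $\W_{p_+,p_-}$ it cannot hold literally, since the module category $\CC_{p_+,p_-}$ has too many simple objects and is not rigid \cite{GRW1}. McRae and Sopin \cite{MS2} single out the proof of a precise version as a principal open problem about this algebra.

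The most detailed information on $\CC_{p_+,p_-}$ so far is due to Nakano. In \cite{Na1} he split the category into thick, thin and semisimple blocks and found the socle series of all indecomposable projective modules, confirming predictions of \cite{GRW1,GRW2}. In \cite{Na2} he computed many fusion products. These results leave open how maps between projective modules compose, and they do not identify the associativity or the braiding.

The purpose of this paper is to determine the category. Let $\Cb$ be the Serre quotient of $\CC_{p_+,p_-}$ by the minimal modules. We prove the following for all $p_\pm$.
\begin{enumerate}
\item $\Cb$ is a modular tensor category. It is ribbon equivalent to an explicit category $\Q$ whose underlying abelian category is $\g$-mod (Theorem~\ref{thm:KL}). The associator is quasi-Hopf, and for odd $p_+p_-$ no Hopf algebra can serve (Corollary~\ref{cor:qH}).
\item Every block of $\CC_{p_+,p_-}$ itself is the module category of an explicit algebra, which depends only on the type of the block (Theorem~\ref{thm:blocks}). As a consequence, the space of vacuum torus conformal blocks has the dimension $\frac12(3p_+-1)(3p_--1)$ suggested by \cite{FGST1,FGST2} (Corollary~\ref{cor:centre}).
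\item The Virasoro category $\mathcal O^0$ of \cite{MS2} has enough projective objects, as conjectured there (Theorem~\ref{thm:O0}).
\end{enumerate}
The first and third results do not use \cite{Na1}. The second takes its socle series as input and upgrades them to a presentation of the endomorphism algebra of a projective generator. We determine the tensor structure only modulo minimal modules. For instance, we do not compute the fusion product of two projective covers of minimal modules.

The vertex algebraic input for the first result is the work of McRae and Sopin \cite{MS1,MS2}. Dividing out the minimal modules is an old suggestion, implicit already in \cite{FGST2} (cf. \cite{TW}). Our plan follows that of Gannon and Negron \cite{GN} for $\W_p$: start from a Temperley--Lieb functor, extend it to Lusztig's quantum group, and trivialize the transparent objects as in \cite{Br,Ne}. Functors from tilting modules to Virasoro modules at our central charge appear in \cite{MY}, and the definition of $\Q$ is modelled on \cite{CGR}. The new feature is that two quantum groups act at once and the quotient identifies their Frobenius parts. A non-degeneracy argument then shows that they account for all of $\Cb$, without any prior knowledge of its projective objects. General rigidity criteria for braided categories have recently been given in \cite{EP,Mc}; the older argument of \cite{CMY} is enough here.

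The sections are arranged as follows. Section~\ref{sec:W} collects the known results on Virasoro and $\W_{p_+,p_-}$-modules. In Section~\ref{sec:quot} we show that $\Cb$ is a braided finite tensor category. In Section~\ref{sec:qg} we construct $\Q$ and characterize it abstractly, and in Section~\ref{sec:KL} we prove the equivalence. Section~\ref{sec:blocks} restores the minimal modules and determines the blocks. Section~\ref{sec:Vir} treats projective Virasoro modules.

\section{The triplet $W$-algebra $\W_{p_+,p_-}$}\label{sec:W}

All categories and functors are $\C$-linear. Tensor categories are meant in the sense of \cite{EGNO}, so they are rigid with simple unit. We write $nM$ for the direct sum of $n$ copies of $M$, and $M^*$ for the contragredient of a module $M$.

\subsection{Virasoro modules}

The central charge is $1-6(p_+-p_-)^2/p_+p_-$ throughout, and
\[
h_{r,s}=\frac{(p_-r-p_+s)^2-(p_+-p_-)^2}{4p_+p_-}.
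\]
Let $M(h)$ and $L(h)$ be the Verma module and the simple module of lowest weight $h$. The \emph{minimal modules} are the $L(h_{r,s})$ with $1\leq r<p_+$, $1\leq s<p_-$. They are the simple modules of the vertex operator algebra $L(0)$, which is rational \cite{Wa}. For $1\leq r\leq p_+$, $1\leq s\leq p_-$ and $n\geq0$ put
\[
L^{(n)}_{r,s}=L(h_{(n+2)p_+-r,s})=L(h_{r,(n+2)p_--s}),\qquad L^{(n)}=L^{(n)}_{1,1}.
\]
These modules are pairwise non-isomorphic, and none is minimal.

Let $\mathcal O$ be the category of finite length Virasoro modules with composition factors $L(h_{r,s})$, $r,s\geq1$. It is braided monoidal, with a right exact product $\boxtimes$ and twist $e^{2\pi iL_0}$ \cite{CJORY}. The Kac module $\K_{r,s}$ is the submodule of the Fock module $F_{r,s}$ generated by the vectors of weight less than $h_{r,s}+rs$. Its character is $\ch M(h_{r,s})-\ch M(h_{r,-s})$, and $\K_{r,0}=\K_{0,s}=0$. The unit of $\mathcal O$ is the universal Virasoro vertex operator algebra $\K_{1,1}$. The modules $\K_{1,2}$ and $\K_{2,1}$ are generated by their lowest weight vectors.

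\begin{prop}[{\cite[Theorem 1.1]{MS1}, \cite[Section 2]{MS2}}]\label{prop:MS}
The following statements hold, as do their mirror images under exchange of the two indices and of $p_+$ and $p_-$.
\begin{enumerate}
\item $\K_{r,s}$ is rigid and self-dual for $1\leq r\leq p_+$, $1\leq s\leq p_-$.
\item For $r,s\geq1$ we have $\K_{r,1}\boxtimes\K_{1,s}\simeq\K_{r,s}$ and an exact sequence
\[
0\to\K_{r,s-1}\to\K_{1,2}\boxtimes\K_{r,s}\to\K_{r,s+1}\to0,
\]
which splits if $p_-\nmid s$. Its surjection is induced by the Heisenberg intertwining operator between Fock modules.
\item For $n\geq0$ and $1\leq s<p_-$ there is an exact sequence
\[
0\to L(h_{1,(n+2)p_--s})\to\K_{1,np_-+s}\to L(h_{1,np_-+s})\to0.
\]
\item $L^{(m)}\boxtimes L^{(n)}\simeq L^{(|m-n|)}\oplus L^{(|m-n|+2)}\oplus\cdots\oplus L^{(m+n)}$, except that for $m=n$ the summand $L^{(0)}$ is replaced by $\K_{1,1}^*$.
\end{enumerate}
\end{prop}

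The next lemma can also be extracted from \cite[Theorem 6.8]{MS1}.

\begin{lem}\label{lem:KL}
For $1\leq r\leq p_+$, $1\leq s\leq p_-$ and $n\geq0$ we have $\K_{r,s}\boxtimes L^{(n)}\simeq L^{(n)}_{r,s}$.
\end{lem}
\begin{proof}
Put $N=n+2$. Splicing the sequences in (3) gives a resolution
\[
\cdots\to\K_{1,(N+2)p_-+1}\to\K_{1,(N+2)p_--1}\to\K_{1,Np_-+1}\to\K_{1,Np_--1}\to L^{(n)}\to0,
\]
which stays exact on tensoring with the rigid module $\K_{r,s}$. By (2) and induction on $s$, for $t\geq s$ we have $\ch(\K_{r,s}\boxtimes\K_{1,t})=\sum_j\ch\K_{r,t+j}$, where $j=1-s,3-s,\dots,s-1$. After cancellation,
\[
\ch(\K_{r,s}\boxtimes L^{(n)})=\sum_{k\geq0}\bigl(\ch\K_{r,(N+2k)p_--s}-\ch\K_{r,(N+2k)p_-+s}\bigr).
\]
This is the Feigin--Fuchs character of $L^{(n)}_{r,s}$ (see \cite{IK}). A module with the character of a simple module is isomorphic to it.
\end{proof}

\subsection{Simple modules and induction}

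Write $\W=\W_{p_+,p_-}$, and let $\CC=\CC_{p_+,p_-}$ be its category of grading restricted generalized modules.

\begin{prop}[\cite{AM1,AM2,TW}]\label{prop:simple}
$\W$ is $C_2$-cofinite. Its simple modules are the minimal modules and the modules $\X^\pm_{r,s}$, $1\leq r\leq p_+$, $1\leq s\leq p_-$. As Virasoro modules,
\begin{gather*}
\X^+_{r,s}=\bigoplus_{n\ \mathrm{even}}(n+1)L^{(n)}_{r,s},\qquad
\X^-_{r,s}=\bigoplus_{n\ \mathrm{odd}}(n+1)L^{(n)}_{r,s},\\
\W=\K_{1,1}\oplus\bigoplus_{n>0\ \mathrm{even}}(n+1)L^{(n)}.
\end{gather*}
The module $I=\X^+_{1,1}$ is an ideal of $\W$ with quotient $L(0)$, and $\W$ acts on the minimal modules through this quotient.
\end{prop}

In particular, the simple modules have linearly independent characters and are self-contragredient. By \cite{Hu}, $\CC$ is a finite abelian braided monoidal category with right exact product and twist $e^{2\pi iL_0}$. There are natural isomorphisms (see \cite{ALSW})
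\begin{equation}\label{eq:adj}
\Hom(M\boxtimes N,P)\simeq\Hom(M,[N,P]),\qquad [N,P]:=(N\boxtimes P^*)^*.
\end{equation}

For $M\in\mathcal O$, let $\F(M)$ be the induced, possibly non-local, $\W$-module. As a Virasoro module it is $\W\boxtimes M$. Let $\mathcal O^0\subset\mathcal O$ be the full subcategory of those $M$ with $\F(M)\in\CC$.

\begin{prop}[{\cite[Section 5]{MS2}}]\label{prop:ind}
$\mathcal O^0$ contains $\K_{1,2}$, $\K_{2,1}$ and all simple objects of $\mathcal O$. It is closed under direct sums, tensor products, quotients and contragredients. The functor $\F:\mathcal O^0\to\CC$ is right exact and braided monoidal, and
\[
\Hom_\W(\F(M),N)\simeq\Hom_{\mathrm{Vir}}(M,N)\qquad(M\in\mathcal O^0,\ N\in\CC).
\]
\end{prop}

It follows that $\mathcal O^0$ is also closed under submodules.

\subsection{Blocks and projective covers}

The results of this subsection are used only in Section~\ref{sec:blocks}. For $1\leq r<p_+$, $1\leq s<p_-$, put $r^\vee=p_+-r$, $s^\vee=p_--s$ and
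\[
S_0=L(h_{r,s}),\quad S_1=\X^+_{r,s},\quad S_2=\X^+_{r^\vee,s^\vee},\quad S_3=\X^-_{r^\vee,s},\quad S_4=\X^-_{r,s^\vee}.
\]

\begin{prop}[{\cite[Sections 3 and 6]{Na1}}]\label{prop:Na}
$\CC$ is the direct sum of two semisimple blocks, $p_++p_--2$ thin blocks and $\frac12(p_+-1)(p_--1)$ thick blocks. A semisimple block has one simple module. A thin block has two simple modules, which are not minimal and have a non-split extension. A thick block has simple modules $S_0,\dots,S_4$ and the following properties.
\begin{enumerate}
\item Let $k\in\{1,2\}$ and $l\in\{3,4\}$. In either order, ${\rm Ext}^1$ is $\C^2$ between $S_k$ and $S_l$, and $\C$ between $S_k$ and $S_0$. It vanishes for all other pairs.
\item For such $k,l$ there is a module $Q_{k,l}$ with top $S_k$ and socle layers $S_k;\ 2S_l\oplus S_0;\ S_k$.
\item The projective cover of $S_0$ has socle layers
\[
S_0;\quad S_1\oplus S_2;\quad 2S_3\oplus S_0\oplus2S_4;\quad S_1\oplus S_2;\quad S_0.
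\]
\item For $k\neq0$, the projective cover of $S_k$ has socle $S_k$ and contains $S_0$ twice as a composition factor.
\end{enumerate}
\end{prop}

\section{The quotient by the minimal modules}\label{sec:quot}

Let $\mathcal N\subset\CC$ be the Serre subcategory of modules all of whose composition factors are minimal. Put $\Cb=\CC/\mathcal N$, and let $\pi:\CC\to\Cb$ be the quotient functor. The category $\Cb$ is finite abelian, with simple objects $\pi\X^\pm_{r,s}$. It is the localization of $\CC$ at the class $\Sigma$ of morphisms with kernel and cokernel in $\mathcal N$.

\begin{lem}\label{lem:descend}
The product, braiding, twist, contragredient and the adjunction \eqref{eq:adj} descend to $\Cb$. The product on $\Cb$ is right exact, and its unit is $\one=\pi\X^+_{1,1}$.
\end{lem}
\begin{proof}
Let $a_M:I\boxtimes M\to M$ be the action map. If $a_M=0$, then $M$ is an $L(0)$-module and lies in $\mathcal N$. Hence $a_I\neq0$, and $a_I$ is onto because $I$ is simple. If $M$ is an extension of two modules killed by $I$, then $a_M(a_I\boxtimes1)=a_M(1\boxtimes a_M)=0$, so $a_M=0$. Thus $M\in\mathcal N$ if and only if $a_M=0$. Since $a_{M\boxtimes N}=a_M\boxtimes1$, the subcategory $\mathcal N$ is a tensor ideal.

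Let $f:M\to M'$ be in $\Sigma$. We claim that $f\boxtimes1_N\in\Sigma$ for all $N$. Right exactness deals with the cokernel, and also with the kernel when $f$ is onto. So suppose that $f$ is injective. Then $a_{M'}=fg$ for some $g:I\boxtimes M'\to M$, and $g(1\boxtimes f)=a_M$. If $j:P\to M\boxtimes N$ is the kernel of $f\boxtimes1$, then
\[
j\,a_P=(a_M\boxtimes1)(1\boxtimes j)=(g\boxtimes1)(1\boxtimes f\boxtimes1)(1\boxtimes j)=0.
\]
Hence $P\in\mathcal N$, which proves the claim.

The contragredient also preserves $\Sigma$. So the functors $\boxtimes$ and $[-,-]$ descend to the localization, together with all natural transformations between them, including the unit and counit of \eqref{eq:adj}. The product remains right exact because it has right adjoints.
\end{proof}

The first paragraph of the proof, applied to $L^{(0)}\subset\K_{1,1}$, shows that the minimal modules also generate a tensor ideal of $\mathcal O$ with only minimal composition factors. Put $\Fb=\pi\F$ and $\chi=\pi\X^-_{1,1}$. Then $\Fb$ kills the minimal modules.

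\begin{lem}\label{lem:simples}
For $1\leq r\leq p_+$ and $1\leq s\leq p_-$ we have
\begin{gather*}
\Fb(\K_{r,s})\simeq\Fb(L^{(0)}_{r,s})\simeq\pi\X^+_{r,s},\qquad \Fb(L^{(1)})\simeq2\chi,\\
\chi\boxtimes\chi\simeq\one,\qquad\pi\X^+_{r,s}\boxtimes\chi\simeq\pi\X^-_{r,s}.
\end{gather*}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:KL} and the exactness of $\K_{r,s}\boxtimes-$, the character of $\F(\K_{r,s})$ is $\ch\X^+_{r,s}$ plus minimal characters. So $\Fb(\K_{r,s})\simeq\pi\X^+_{r,s}$. Propositions \ref{prop:MS}(4) and \ref{prop:simple} give
\[
\ch\F(L^{(0)})=\ch\X^+_{1,1},\qquad\ch\F(L^{(1)})=2\ch\X^-_{1,1},\qquad\ch\F(L^{(2)})=3\ch\W.
\]
The first equality yields $\Fb(L^{(0)})\simeq\one$, and then $\Fb(L^{(0)}_{r,s})\simeq\pi\X^+_{r,s}$ by Lemma~\ref{lem:KL}. The space $\Hom_\W(\F(L^{(1)}),\X^-_{1,1})$ has dimension two by Proposition~\ref{prop:ind}, so the second equality yields $\F(L^{(1)})\simeq2\X^-_{1,1}$.

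Right exactness gives $\Fb(\K_{1,1}^*)\simeq\Fb(L^{(0)})\simeq\one$. Therefore
\[
4(\chi\boxtimes\chi)\simeq\Fb(L^{(1)}\boxtimes L^{(1)})\simeq\one\oplus\Fb(L^{(2)})
\]
has exactly four composition factors, all equal to $\one$. Thus $\chi\boxtimes\chi\simeq\one$, and $\pi\X^+_{r,s}\boxtimes\chi$ is simple. Two copies of this simple object make up $\Fb(L^{(1)}_{r,s})$, which maps onto $\pi\X^-_{r,s}$ by Proposition~\ref{prop:ind}.
\end{proof}

\begin{prop}\label{prop:rigid}
$\Cb$ is a braided finite tensor category.
\end{prop}
\begin{proof}
Only rigidity remains, and we argue as in \cite{CMY}. The simple objects are rigid by Lemma~\ref{lem:simples} and Proposition~\ref{prop:MS}(1). In a closed braided monoidal category, $Y$ is rigid if and only if the canonical map $Z\boxtimes[Y,\one]\to[Y,Z]$ is invertible for all $Z$. Since $\pi\W^*\simeq\one$, the functor $Y\mapsto[Y,\one]\simeq Y^*$ is exact. Hence an exact sequence $0\to Y_1\to Y\to Y_2\to0$ gives a commutative diagram with exact rows
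\[
\begin{array}{ccccccccc}
&&Z\boxtimes[Y_2,\one]&\to&Z\boxtimes[Y,\one]&\to&Z\boxtimes[Y_1,\one]&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&[Y_2,Z]&\to&[Y,Z]&\to&[Y_1,Z].
\end{array}
\]
If $Y_1$ and $Y_2$ are rigid, the snake lemma shows that $Y$ is rigid. Induction on the length finishes the proof.
\end{proof}

\section{The quantum group $\g$}\label{sec:qg}

\subsection{The ribbon category $\Q$}

Put $\xi_\pm=\exp(\pi ip_\mp/2p_\pm)$, $\zeta_\pm=\xi_\pm^2$ and $[n]_\pm=(\zeta_\pm^n-\zeta_\pm^{-n})/(\zeta_\pm-\zeta_\pm^{-1})$. The algebra $\g$ of \cite{FGST2} has generators $e_\pm,f_\pm,K$. The generators $e_+,f_+$ commute with $e_-,f_-$, and
\begin{gather*}
e_\pm^{p_\pm}=f_\pm^{p_\pm}=0,\qquad K^{2p_+p_-}=1,\qquad [e_\pm,f_\pm]=\frac{K^{p_\mp}-K^{-p_\mp}}{\zeta_\pm-\zeta_\pm^{-1}},\\
Ke_\pm K^{-1}=e^{2\pi i/p_\pm}e_\pm,\qquad Kf_\pm K^{-1}=e^{-2\pi i/p_\pm}f_\pm.
\end{gather*}
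Its simple modules are $\mathsf X^\pm_{r,s}$, $1\leq r\leq p_+$, $1\leq s\leq p_-$. Here $\mathsf X^\pm_{r,s}$ has dimension $rs$, and $K$ acts on its highest weight vector by $\pm\exp\pi i(\frac{r-1}{p_+}+\frac{s-1}{p_-})$.

Let $\mathcal G$ be the category of finite dimensional $\Z^2$-graded spaces, with grading operators $H_+,H_-$, equipped with operators $E_\pm,F_\pm$ such that operators with opposite subscripts commute and
\[
[H_\pm,E_\pm]=2E_\pm,\quad[H_\pm,F_\pm]=-2F_\pm,\quad[E_\pm,F_\pm]=[H_\pm]_\pm,\quad E_\pm^{p_\pm}=F_\pm^{p_\pm}=0.
\]
On tensor products, $E_\pm$ acts by $E_\pm\otimes\zeta_\pm^{H_\pm}+1\otimes E_\pm$ and $F_\pm$ by $F_\pm\otimes1+\zeta_\pm^{-H_\pm}\otimes F_\pm$. We use the standard $R$-matrices, multiplied by a sign bicharacter, to define the braiding:
\begin{equation}\label{eq:R}
\begin{gathered}
c=\mathrm{flip}\circ(-1)^{H_+\otimes H_-}R_+R_-,\\
R_\pm=\xi_\pm^{H_\pm\otimes H_\pm}\sum_{n=0}^{p_\pm-1}\zeta_\pm^{n(n-1)/2}\frac{(\zeta_\pm-\zeta_\pm^{-1})^n}{[n]_\pm!}E_\pm^n\otimes F_\pm^n.
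\end{gathered}
\end{equation}
The standard twist multiplied by $(-1)^{H_++H_-+H_+H_-}$ makes $\mathcal G$ a ribbon category. On a highest weight vector of weight $(\lambda,\mu)$ this twist acts by
\begin{equation}\label{eq:twist}
(-1)^{\lambda+\mu+\lambda\mu}\xi_+^{\lambda(\lambda+2)}\xi_-^{\mu(\mu+2)}=e^{2\pi ih_{\lambda+1,\mu+1}}.
\end{equation}
Every object of $\mathcal G$ is a $\g$-module through
\begin{equation}\label{eq:res}
K=\exp\pi i\Bigl(\frac{H_+}{p_+}+\frac{H_-}{p_-}\Bigr),\qquad e_\pm=(-1)^{H_\mp}E_\pm,\qquad f_\pm=F_\pm,
\end{equation}
because $K^{p_\mp}=(-1)^{H_\mp}\zeta_\pm^{H_\pm}$. The weights on which $K=1$ form the lattice
\[
\Gamma=\{(mp_+,np_-)\mid m+n\ \text{even}\},
\]
which has index $2p_+p_-$ in $\Z^2$ and basis $\gamma_1=(p_+,p_-)$, $\gamma_2=(2p_+,0)$.

For $\gamma=(mp_+,np_-)\in\Gamma$, let $\C_\gamma$ be the one dimensional object of weight $\gamma$. Its monodromy with a vector of weight $(\lambda,\mu)$ is
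\begin{equation}\label{eq:mono}
(-1)^{(m+n)(p_-\lambda+p_+\mu)}=1.
\end{equation}
Its self-braiding is $i^{p_+p_-(m+n)^2}=1$, and its twist is $1$ by \eqref{eq:twist}. The braiding of $\C_{\gamma_1}$ with $\C_{\gamma_2}$ is $(-1)^{p_+p_-}$ in either order. Hence
\[
B=\C\langle t_1^{\pm1},t_2^{\pm1}\rangle\big/\bigl(t_1t_2-(-1)^{p_+p_-}t_2t_1\bigr)=\bigoplus_{\gamma\in\Gamma}\C_\gamma,\qquad\deg t_j=\gamma_j,
\]
is a transparent commutative algebra in $\Ind\mathcal G$ with trivial twist.

\begin{dfn}
$\Q$ is the category of finitely generated right $B$-modules in $\Ind\mathcal G$, with the product $\otimes_B$ and the braiding and twist induced from $\mathcal G$.
\end{dfn}

\begin{prop}\label{prop:Q}
$\Q$ is a finite ribbon tensor category. There is an equivalence of abelian categories $\Q\simeq\g\text{-}\mathrm{mod}$ which takes $X\otimes B$, for $X\in\mathcal G$, to $X$ with the action \eqref{eq:res}.
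\end{prop}
\begin{proof}
A right $B$-module structure consists of invertible operators $T_j$ of degree $\gamma_j$ with $T_1T_2=(-1)^{p_+p_-}T_2T_1$, which are morphisms $X\otimes\C_{\gamma_j}\to X$. For $\gamma_j=(mp_+,np_-)$, the last condition says that $T_j$ commutes with $F_\pm$ and that
\[
E_+T_j=(-1)^{mp_-}T_jE_+,\qquad E_-T_j=(-1)^{np_+}T_jE_-.
\]
As $m+n$ is even, this means exactly that $T_j$ commutes with the operators \eqref{eq:res}.

Put $T_2'=T_2(-1)^{p_+p_-H_+}$. Then $T_1$ and $T_2'$ commute with each other and with $\g$, so they give an action of $\Gamma$ which shifts the weights. Taking coinvariants defines a functor to $\g$-mod. Its inverse sends $Y$ to the graded space whose component of weight $w$ is the eigenspace of $K$ in $Y$ for the eigenvalue that \eqref{eq:res} assigns to $w$. The coinvariants of $X\otimes B$ are $X$.

Every graded $B$-module is free, so $\otimes_B$ is exact. Every object of $\Q$ is the cokernel of a map between rigid objects $X\otimes B$, and is therefore rigid. The unit $B$ corresponds to the trivial module and is simple.
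\end{proof}

\subsection{Lusztig's quantum groups}

Let $\U$ be the category of finite dimensional weight modules for the tensor product of Lusztig's divided power quantum groups of $\mathfrak{sl}_2$ at $\zeta_+$ and $\zeta_-$, with the braiding \eqref{eq:R}. Forgetting the divided powers and then applying $-\otimes B$ gives an exact braided tensor functor
\[
\Psi:\U\to\Q.
\]
Let $D(\lambda,\mu)\in\U$ be the simple object of highest weight $(\lambda,\mu)$, and put $V_+=D(1,0)$, $V_-=D(0,1)$. Let $\mathcal T\subset\U$ consist of the summands of direct sums of tensor products of $V_+$ and $V_-$. We use the following standard facts (see \cite{APW,CP,Os}).
\begin{itemize}
\item[(U1)] $\U$ has enough projectives, they lie in $\mathcal T$, and $D(p_+-1,p_--1)$ is projective.
\item[(U2)] The tensor powers of $V_\pm$ form the Temperley--Lieb category with loop value $-\zeta_\pm-\zeta_\pm^{-1}$. The braiding on $V_\pm\otimes V_\pm$ is $\xi_\pm+\xi_\pm^{-1}\coev\circ\ev$.
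\item[(U3)] For $\mu\leq p_--2$ we have $V_-\otimes D(\lambda,\mu)\simeq D(\lambda,\mu-1)\oplus D(\lambda,\mu+1)$, with $D(\lambda,-1)=0$. The composition factors of $V_-\otimes D(0,p_--1)$ are $D(0,p_-)$ and two copies of $D(0,p_--2)$. The same holds for $V_+$.
\item[(U4)] The objects killed by $E_\pm$ and $F_\pm$ are the direct sums of the $D(mp_+,np_-)$. These tensor like the simple $SL_2\times SL_2$-modules of highest weight $(m,n)$.
\end{itemize}

Let $\mathcal Z\subset\U$ be the subcategory of transparent objects.

\begin{lem}\label{lem:Z}
$\mathcal Z$ consists of the direct sums of the $D(mp_+,np_-)$ with $m+n$ even.
\end{lem}
\begin{proof}
These objects are transparent by \eqref{eq:mono}. Conversely, let $X$ be transparent. Regard operators on $X\otimes V_\pm$ as $2\times2$ matrices of operators on $X$. The monodromy is $(-1)^{H_\mp}(R_\pm)_{21}R_\pm$, and the last two factors are triangular of opposite types. As the product is $1$, both are diagonal, so $E_\pm=F_\pm=0$ on $X$. The diagonal entries then give $K^{p_\mp}=1$. Hence $K=1$, and (U4) applies.
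\end{proof}

\subsection{A characterization of $\Q$}

The following extension argument comes from the theory of abelian envelopes \cite{BEO,Co}.

\begin{lem}\label{lem:ext}
Let $\mathcal A$ and $\E$ be braided tensor categories, where $\mathcal A$ has enough projectives. Let $\mathcal S\subset\mathcal A$ be a full additive monoidal subcategory containing the projectives. Let $\Phi_0:\mathcal S\to\E$ be a braided monoidal functor with $\Phi_0(P)\neq0$ for some projective $P$. Then $\Phi_0$ extends to an exact braided tensor functor $\Phi:\mathcal A\to\E$.
\end{lem}
\begin{proof}
For a projective resolution $P_\bullet\to X$, put $\Phi(X)=H_0(\Phi_0P_\bullet)$. The augmented complex $P\otimes P_\bullet\to P\otimes X$ resolves a projective object by projectives. It is therefore contractible, and stays so under $\Phi_0$. The functor $\Phi_0(P)\otimes-$ is exact and faithful. It follows that $\Phi_0P_\bullet$ has no higher homology, so that $\Phi$ is exact, and that $\Phi(X)\simeq\Phi_0(X)$ for $X\in\mathcal S$. The tensor product of projective resolutions of $X$ and $Y$ resolves $X\otimes Y$. This gives the monoidal structure of $\Phi$ and its compatibility with the braidings.
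\end{proof}

\begin{dfn}
An exact braided tensor functor $\Phi:\U\to\E$ to a braided finite tensor category is \emph{admissible} if
\begin{itemize}
\item[\rm(i)] for $Z\in\mathcal Z$, all composition factors of $\Phi(Z)$ are $\one$, and
\item[\rm(ii)] every simple object of $\E$ is a quotient of some $\Phi(X)$.
\end{itemize}
\end{dfn}

In a finite tensor category over $\C$ we have ${\rm Ext}^1(\one,\one)=0$ \cite[Theorem 4.4.1]{EGNO}. So (i) says that $\Phi(Z)$ is a direct sum of copies of $\one$. We also need Shimizu's formula \cite{Sh}. Let $\E'$ be a full subcategory of a braided finite tensor category $\E$, closed under sums, subquotients, products and duals. If $\E''$ is its centralizer and $Z_2(\E)$ is the subcategory of transparent objects of $\E$, then
\begin{equation}\label{eq:Sh}
\FP(\E')\FP(\E'')=\FP(\E)\FP(\E'\cap Z_2(\E)).
\end{equation}
Also by \cite{Sh}, $\E$ is non-degenerate if and only if $Z_2(\E)$ is trivial.

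\begin{prop}\label{prop:unique}
\begin{enumerate}
\item If $\Phi:\U\to\E$ is admissible, then $\E$ is non-degenerate, and every projective object of $\E$ is a direct summand of some $\Phi(X)$.
\item If $\Phi_j:\U\to\E_j$ $(j=1,2)$ are admissible, there is a braided tensor equivalence $\Theta:\E_1\to\E_2$ with $\Theta\Phi_1(X)\simeq\Phi_2(X)$ for all $X$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\Phi^r:\E\to\Ind\U$ be the right adjoint of $\Phi$. By rigidity, $\Phi^r(M)\otimes Y\simeq\Phi^r(M\otimes\Phi Y)$. We claim that if $M$ centralizes every $\Phi(Y)$, then $\Phi^r(M)\in\Ind\mathcal Z$.

Let $\iota:X\to\Phi^r(M)$ be a finite dimensional subobject, with adjoint $f:\Phi X\to M$. Then $\iota\otimes1_Y$ is adjoint to $f\otimes1$. Writing $c^2$ for the monodromy, we have
\[
(f\otimes1)\,c^2_{\Phi X,\Phi Y}=c^2_{M,\Phi Y}\,(f\otimes1)=f\otimes1.
\]
Hence $(\iota\otimes1)c^2_{X,Y}=\iota\otimes1$. Since $\iota\otimes1$ is injective, $c^2_{X,Y}=1$, as claimed.

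Let $\E'$ consist of the subquotients of the objects $\Phi(X)$, and let $M$ be a simple object of its centralizer $\E''$. By (ii), $\Phi^r(M)\neq0$. By the claim, $M$ receives a nonzero map from $\Phi(Z)$ for some $Z\in\mathcal Z$, so $M\simeq\one$ by (i). Thus $\E''$ is trivial, and so is $Z_2(\E)\subset\E''$. Now \eqref{eq:Sh} gives $\FP\E'=\FP\E$, whence $\E'=\E$ by \cite[Proposition 6.3.3]{EGNO}. Projective objects of $\E$ are injective, so a projective subquotient of $\Phi(X)$ is a direct summand.

(2) Put $O_j=\Phi_j^r(\one)$, with counit $\delta_j:\Phi_j(O_j)\to\one$. It is an algebra whose multiplication $m_j$ is adjoint to $\delta_j\otimes\delta_j$, and it lies in $\Ind\mathcal Z$ by the claim. By (i), $\Phi_j$ restricts to a symmetric fibre functor on $\mathcal Z$. The algebra $O_j$ represents the dual of this functor, with its monoidal structure. The category $\mathcal Z$ is finitely generated, so its symmetric fibre functors over $\C$ are all isomorphic \cite[Theorem 3.2]{DM}. Hence $O_1\simeq O_2$ as algebras.

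Adjunction gives bijections
\[
\Hom(X,Y\otimes O_j)\to\Hom(\Phi_jX,\Phi_jY),\qquad g\mapsto(1\otimes\delta_j)\Phi_j(g).
\]
Under them, composition and tensor product of morphisms become
\[
(1\otimes m_j)(g'\otimes1)g\qquad\text{and}\qquad(1\otimes1\otimes m_j)(1\otimes c_{O_j,Y'}\otimes1)(g\otimes g'),
\]
where $Y'\otimes O_j$ is the target of $g'$. A morphism $\Phi_j(f)$ corresponds to $f$ tensored with the unit of $O_j$. All of this depends only on the algebra $O_j$.

So the full subcategories $\mathcal S_j\subset\E_j$ of summands of objects $\Phi_j(X)$ are equivalent as braided monoidal categories, compatibly with $\Phi_1$ and $\Phi_2$. They contain the projectives by (1). By Lemma~\ref{lem:ext}, this equivalence and its inverse extend to exact braided tensor functors between $\E_1$ and $\E_2$. Their composites are exact and isomorphic to the identity on projectives, hence on all objects.
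\end{proof}

\section{The Kazhdan--Lusztig correspondence}\label{sec:KL}

\begin{lem}\label{lem:TL}
There is a braided monoidal functor $\Phi_0:\mathcal T\to\Cb$ with $\Phi_0(V_+)=\Fb(\K_{2,1})$ and $\Phi_0(V_-)=\Fb(\K_{1,2})$.
\end{lem}
\begin{proof}
Let $\K=\K_{1,2}$, and let $\ev$ and $\coev$ define its self-duality in $\mathcal O$. Write $\ev\circ\coev=d$ and $U=\coev\circ\ev$. Since $\operatorname{End}\K=\C$, the maps $\ev$ and $\coev$ span the morphism spaces that contain them. By Proposition~\ref{prop:MS}(2), $\coev$ is therefore the kernel of the surjection $\varphi:\K\boxtimes\K\to\K_{1,3}$.

The lowest weight vector $|\alpha\rangle$ of $\K$ has Heisenberg weight $\alpha$ with $\alpha^2=p_+/2p_-$. The intertwining operator defining $\varphi$ sends $|\alpha\rangle\otimes|\alpha\rangle$ to $z^{\alpha^2}(|2\alpha\rangle+\cdots)$. Skew-symmetry gives $\varphi\circ c=e^{\pi i\alpha^2}\varphi=\xi_-\varphi$. Thus $c-\xi_-$ factors through $\coev$, and $c=\xi_-+bU$ for some $b\in\C$.

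The naturality relation $(1\boxtimes c)(c\boxtimes1)(1\boxtimes\coev)=\coev\boxtimes1$ now reads
\[
(\xi_-^2+\xi_-bd+b^2)(1\boxtimes\coev)+\xi_-b\,(\coev\boxtimes1)=\coev\boxtimes1.
\]
The maps $1\boxtimes\coev$ and $\coev\boxtimes1$ are linearly independent, because $1$ and $U$ are. Hence $b=\xi_-^{-1}$ and $d=-\zeta_--\zeta_-^{-1}$. By (U2) and the universal property of the Temperley--Lieb category, we obtain a braided monoidal functor $\Phi_-$ on the tensor powers of $V_-$, with $\Phi_-(V_-)=\Fb(\K_{1,2})$. In the same way $\K_{2,1}$ gives $\Phi_+$.

The twist is scalar on every Kac module, and $h_{2,2}-h_{2,1}-h_{1,2}=-\frac12$. So the monodromy on $\K_{2,1}\boxtimes\K_{1,2}\simeq\K_{2,2}$ is $-1$. For tensor powers $X$ of $V_+$ and $Y$ of $V_-$, put $\Phi_0(X\otimes Y)=\Phi_+(X)\boxtimes\Phi_-(Y)$. The braiding $c_{\Phi_-Y,\Phi_+X'}$ makes $\Phi_0$ monoidal. With this structure, the braiding of $\Phi_0(X\otimes Y)$ with $\Phi_0(X'\otimes Y')$ is $\Phi_+(c_{X,X'})\boxtimes\Phi_-(c_{Y,Y'})$ multiplied by the monodromy of $\Phi_+X$ with $\Phi_-Y'$. That monodromy is the sign in \eqref{eq:R}. So $\Phi_0$ is braided, and it extends to sums and summands.
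\end{proof}

\begin{thm}\label{thm:KL}
$\Cb$ is a modular tensor category, that is, a non-degenerate finite ribbon category. There is a ribbon equivalence
\[
\Theta:\CC_{p_+,p_-}/\mathcal N\longrightarrow\Q
\]
which takes $\X^\pm_{r,s}$ to $\mathsf X^\pm_{r,s}$. In particular, $\Cb\simeq\g\text{-}\mathrm{mod}$ as abelian categories.
\end{thm}
\begin{proof}
Compare (U3) with Proposition~\ref{prop:MS}(2). By induction and Lemma~\ref{lem:simples}, for $1\leq r\leq p_+$ and $1\leq s\leq p_-$ the object $D(r-1,s-1)$ lies in $\mathcal T$ and
\begin{equation}\label{eq:match}
\Phi_0(D(r-1,s-1))\simeq\Fb(\K_{r,s})\simeq\pi\X^+_{r,s}.
\end{equation}
In particular, $\Phi_0$ is nonzero on the projective object $D(p_+-1,p_--1)$. By Proposition~\ref{prop:rigid} and Lemma~\ref{lem:ext}, it extends to an exact braided tensor functor $\Phi:\U\to\Cb$. We show that $\Phi$ is admissible.

By Proposition~\ref{prop:MS}(2) and (3), the module $\K_{1,2}\boxtimes\K_{1,p_-}$ has a filtration with factors $\K_{1,p_--1}$, $L^{(1)}$ and $L^{(0)}_{1,p_--1}$. Its image under $\Fb$ is $\Phi(V_-\otimes D(0,p_--1))$. By right exactness and Lemma~\ref{lem:simples}, the composition factors of this image are among two copies of $\pi\X^+_{1,p_--1}$ and two copies of $\chi$. By (U3) and \eqref{eq:match}, the first two are accounted for by $D(0,p_--2)$. So all composition factors of $\Phi(D(0,p_-))$ are $\chi$. This object is nonzero, since exact tensor functors are faithful. The same holds for $\Phi(D(p_+,0))$.

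By (U4), all composition factors of $\Phi(D(mp_+,np_-))$ are $\chi^{\boxtimes(m+n)}$. Together with $\chi\boxtimes\chi\simeq\one$ and Lemma~\ref{lem:Z}, this gives (i). Condition (ii) follows from \eqref{eq:match} and the fact that $\pi\X^-_{r,s}$ is a quotient of $\Phi(D(r-1,s-1)\otimes D(0,p_-))$.

The functor $\Psi$ is also admissible. Indeed, by Proposition~\ref{prop:Q} it takes $\mathcal Z$ to trivial modules, $D(r-1,s-1)$ to $\mathsf X^+_{r,s}$, and $D(r-1,s-1)\otimes D(0,p_-)$ to $2\mathsf X^-_{r,s}$. Proposition~\ref{prop:unique} now shows that $\Cb$ is non-degenerate, and provides a braided equivalence $\Theta$ with the stated effect on simple objects.

It remains to compare the twists. By (U1) and Proposition~\ref{prop:unique}(1), every object of $\Cb$ is a quotient of a sum of tensor products of the $\Phi(V_\pm)$. So a twist is determined by its values on these two objects. On $\pi\X^+_{2,1}$ and $\pi\X^+_{1,2}$ the twist is $e^{2\pi ih_{2,1}}$ and $e^{2\pi ih_{1,2}}$, respectively. These are its values on $\Psi(V_\pm)$ by \eqref{eq:twist}.
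\end{proof}

\begin{corollary}\label{cor:qH}
The algebra $\g$ has a ribbon quasi-Hopf structure for which $\Cb\simeq\g\text{-}\mathrm{mod}$ as ribbon categories. If $p_+p_-$ is odd, then $\Cb$ is not tensor equivalent to the module category of any Hopf algebra.
\end{corollary}
\begin{proof}
The dimension of the $\g$-module attached to an object of $\Q$ is its rank over $B$. This is multiplicative, so it equals the Frobenius--Perron dimension. Hence the forgetful functor of $\g$-mod is a quasi-fibre functor on $\Q$, and reconstruction gives the first assertion (see \cite[Proposition 6.1.14]{EGNO}).

The object $\Theta(\chi)=\C_{(p_+,0)}\otimes B$ has order two and self-braiding $\xi_+^{p_+^2}=i^{p_+p_-}$. For odd $p_+p_-$ the square of this number is $-1$. Then the subcategory generated by $\chi$ has the nontrivial associator in $H^3(\Z/2,\C^\times)$ and admits no fibre functor.
\end{proof}

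\section{The blocks of $\CC_{p_+,p_-}$}\label{sec:blocks}

\subsection{Quivers with relations}

\begin{dfn}\label{dfn:alg}
\begin{enumerate}
\item $\Lambda_{\rm thin}$ is generated by orthogonal idempotents $\ep_1,\ep_2$ with sum $1$ and elements $x_1,x_2$, subject to $x_i\ep_1=\ep_2x_i$ and $x_ix_j+x_jx_i=0$ for all $i,j$.
\item Let $\sigma=(13)(24)$ and $\tau=(14)(23)$. The algebra $\Lambda$ is generated by orthogonal idempotents $\ep_1,\dots,\ep_4$ with sum $1$ and pairwise anticommuting elements $x_1,x_2,y_1,y_2$ of square zero, subject to
\[
x_i\ep_k=\ep_{\sigma(k)}x_i,\qquad y_i\ep_k=\ep_{\tau(k)}y_i.
\]
\item $\Lambda_{\rm thick}$ is obtained by adding to the quiver of $\Lambda$ a vertex $\ep_0$ and arrows $u_k=\ep_ku_k\ep_0$, $v_k=\ep_0v_k\ep_k$ for $k=1,2$. Put $u=u_1+u_2$, $v=v_1+v_2$ and $z_i=x_i-y_i$. The relations are those of $\Lambda$ together with
\begin{equation}\label{eq:rel}
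z_iu=0,\qquad vz_i=0,\qquad uv=z_1z_2(\ep_1+\ep_2),\qquad vu=0.
\end{equation}
\end{enumerate}
\end{dfn}

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=1.1]
\node (n0) at (-2.2,0) {$S_0$};
\node (n1) at (0,1) {$S_1$};
\node (n2) at (0,-1) {$S_2$};
\node (n3) at (3,1) {$S_3$};
\node (n4) at (3,-1) {$S_4$};
\draw[<->] (n0) -- node[above left] {$u_1,v_1$} (n1);
\draw[<->] (n0) -- node[below left] {$u_2,v_2$} (n2);
\draw[<->] (n1) -- node[above] {$x_1,x_2$} (n3);
\draw[<->] (n2) -- node[below] {$x_1,x_2$} (n4);
\draw[<->] (n1) -- node[pos=0.3,left=4pt] {$y_1,y_2$} (n4);
\draw[<->] (n2) -- node[pos=0.3,left=4pt] {$y_1,y_2$} (n3);
\end{tikzpicture}
\caption{The quiver of $\Lambda_{\rm thick}$.}
\end{figure}

Each $\Lambda\ep_k$ is free of rank one over the exterior algebra on $x_1,x_2,y_1,y_2$, so $\dim\Lambda=64$. We have $\Lambda\simeq\Lambda_{\rm thin}\otimes\Lambda_{\rm thin}$, by multiplying the generators of the second factor by $\ep_1-\ep_2$ in the first.

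Put $\omega_x=x_1x_2$ and $\omega_y=y_1y_2$. We record some consequences of the first two relations in \eqref{eq:rel}. The relation $z_iu=0$ says that $x_iu_1=y_iu_2$ and $x_iu_2=y_iu_1$. It implies that $\Lambda u_1+\Lambda u_2$ is spanned by the eight elements
\begin{equation}\label{eq:span}
u_k,\qquad x_iu_k,\qquad\omega_xu_k=\omega_yu_k,
\end{equation}
and that elements of $\Lambda$ of degree at least three kill $u_k$. The relation $vz_i=0$ has the mirror consequences. Together they give
\[
v_1x_1x_2u_1=v_2y_1x_2u_1=-v_2x_2y_1u_1=v_2x_1x_2u_2=:\omega_0.
\]
So $\sum_{k,l}v_k\Lambda u_l$ is spanned by $v_1u_1$, $v_2u_2$ and $\omega_0$. The third relation removes every factor $u_kv_l$ from a path, and the fourth gives $v_2u_2=-v_1u_1$. Hence
\begin{equation}\label{eq:83}
\dim\Lambda_{\rm thick}\leq64+8+8+3=83.
\end{equation}

\begin{thm}\label{thm:blocks}
Every thin block of $\CC_{p_+,p_-}$ is equivalent to $\Lambda_{\rm thin}\text{-}\mathrm{mod}$. Every thick block is equivalent to $\Lambda_{\rm thick}\text{-}\mathrm{mod}$, the projective cover of $S_k$ corresponding to $\Lambda_{\rm thick}\ep_k$. Moreover $\dim\Lambda_{\rm thick}=83$.
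\end{thm}
\begin{proof}
\emph{Step 1: the quotient.} The algebra $\g$ is the quotient of a tensor product of two restricted quantum groups of $\mathfrak{sl}_2$ by the relation $K_+^{p_+}=K_-^{p_-}$ between two central involutions \cite{FGST2}. It is therefore a direct factor of that product. Each block of a restricted quantum group has basic algebra $\C$ or $\Lambda_{\rm thin}$ \cite{Su,NT,KS}. This is usually stated for $\zeta=e^{\pi i/p}$, but the algebra depends only on $\zeta^2$, and the primitive $p$-th roots of unity are Galois conjugate. By Theorem~\ref{thm:KL}, each block of $\Cb$ thus has basic algebra $\C$, $\Lambda_{\rm thin}$ or $\Lambda$. A thin block is unchanged by $\pi$ and has two simple objects, which proves the first assertion.

Write a thick block as $A$-mod, with $A$ basic and idempotents $\ep_0,\dots,\ep_4$, and put $\ep=1-\ep_0$. Its image in $\Cb$ is $\ep A\ep$-mod. The non-split extensions among $S_1,\dots,S_4$ remain non-split there. So $\ep A\ep\simeq\Lambda$, and after exchanging $x$ and $y$ if necessary the idempotents match. By Proposition~\ref{prop:Na}(3) and (4),
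\[
\dim\ep_kA\ep_0=\dim\ep_0A\ep_k=2\quad(k\neq0),\qquad\dim\ep_0A\ep_0=3.
\]
Hence $\dim A=83$. By Proposition~\ref{prop:Na}(1) we can choose $u_k\in\ep_kA\ep_0$ and $v_k\in\ep_0A\ep_k$, for $k=1,2$, such that
\[
\ep A\ep_0=\Lambda u_1+\Lambda u_2,\qquad\ep_0A\ep=v_1\Lambda+v_2\Lambda.
\]
These elements, $\ep_0$ and $\Lambda$ generate $A$. In view of \eqref{eq:83}, it suffices to modify the generators so that \eqref{eq:rel} holds.

\emph{Step 2: non-vanishing.} The element $u_kv_k$ lies in the radical of $\ep_k\Lambda\ep_k$, so
\[
u_kv_k=(\alpha_k\omega_x+\beta_k\omega_y+\gamma_k\omega_x\omega_y)\ep_k.
\]
We claim that $\alpha_k\beta_k\neq0$. Let $Q=Q_{k,\sigma(k)}$, with generator $m\in\ep_kQ$. Its composition factors show that the $y_i$ act on it by zero. The space $\ep_kQ$ is the sum of $\C m$ and the socle, so the line $\ep_0Q=v_k\ep_kQ$ is spanned by $v_km$. This line is not in the socle, and $u_k$ is the only arrow that can act nontrivially on it. Hence $0\neq u_kv_km=\alpha_k\omega_xm$. The same argument for $Q_{k,\tau(k)}$ gives $\beta_k\neq0$.

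\emph{Step 3: the relation $z_iu=0$.} The elements $x_iu_kv_k=\beta_kx_i\omega_y\ep_k$, $i=1,2$, are linearly independent. So $x_1u_k,x_2u_k$ is a basis of $\ep_{\sigma(k)}A\ep_0$. Likewise $y_1u_k,y_2u_k$ is a basis of $\ep_{\tau(k)}A\ep_0$, and $\omega_yu_1\neq0$.

After a linear change of $y_1,y_2$ we may assume that $x_iu_1=y_iu_2$. Write $x_iu_2=\sum_j\mu_{ij}y_ju_1$ with $(\mu_{ij})$ invertible. Multiply on the left by $y_l$ and use $y_lx_iu_2=-x_iy_lu_2=x_lx_iu_1$. This gives
\[
x_lx_iu_1=\sum_j\mu_{ij}\,y_ly_ju_1.
\]
For $l=i$ we get $\mu_{12}=\mu_{21}=0$. For $l\neq i$ we get $\mu_{11}\omega_yu_1=\omega_xu_1=\mu_{22}\omega_yu_1$. So the matrix is a nonzero scalar $t^2$. Replacing $y_i$ by $ty_i$ and $u_2$ by $t^{-1}u_2$, we obtain $z_iu=0$. The conclusion of Step 2 is unaffected by these changes.

\emph{Step 4: the relation $uv=z_1z_2(\ep_1+\ep_2)$.} The element $uv_k\in(\ep_1+\ep_2)\Lambda\ep_k$ has even degree and is killed on the left by $z_1$ and $z_2$. As $\Lambda\ep_k$ is free over the exterior algebra on $z_1,z_2,x_1,x_2$, we have
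\[
uv_k=z_1z_2(\alpha+\gamma\omega_x)\ep_k
\]
for some scalars $\alpha,\gamma$. Multiplying on the left by $\ep_k$ shows that $\alpha=\alpha_k\neq0$. So $(\alpha+\gamma\omega_x)\ep_k$ is invertible in $\ep_k\Lambda\ep_k$. Multiplying $v_k$ on the right by its inverse gives $uv_k=z_1z_2\ep_k$.

\emph{Step 5: the relation $vz_i=0$.} Left multiplication by $u$ maps the eight dimensional space $\ep_0A\ep$ onto $z_1z_2(\ep_1+\ep_2)\Lambda$. The latter has the basis
\[
z_1z_2\ep_k,\qquad z_1z_2\omega_x\ep_k,\qquad z_1z_2x_i\ep_l\qquad(k=1,2;\ l=3,4;\ i=1,2).
\]
So the map is injective. Since $uvz_i=z_1z_2z_i(\ep_3+\ep_4)=0$, we get $vz_i=0$.

\emph{Step 6: the relation $vu=0$.} The three relations obtained so far are homogeneous. By \eqref{eq:span}, they show that every path of length at least four in $A\ep_0$ is a multiple of $\omega_0$. By Proposition~\ref{prop:Na}(3), $A\ep_0$ has Loewy length five and simple socle. So $\omega_0$ is nonzero and spans this socle. Now $u(vu)=z_1z_2u=0$, so $vu$ lies in the socle, say $vu=\kappa\omega_0$. Put
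\[
u_1'=u_1-\kappa\omega_xu_1,\qquad u'=u_1'+u_2,\qquad x_i'=x_i-\kappa x_i\omega_y\ep_1,\qquad z_i'=x_i'-y_i.
\]
Then
\[
x_i'x_j'=x_ix_j\bigl(1-\kappa\omega_y(\ep_1+\ep_3)\bigr),\qquad x_i'y_j=x_iy_j,\qquad y_jx_i'=y_jx_i,
\]
so the relations of $\Lambda$ still hold. We have $z_i'u'=0$ and $vz_i'=0$, because elements of $\Lambda$ of degree at least three kill $u_k$ and $v_k$. Finally,
\begin{gather*}
u'v=z_1z_2(\ep_1+\ep_2)-\kappa\omega_x\omega_y\ep_1=z_1'z_2'(\ep_1+\ep_2),\\
vu'=vu-\kappa\omega_0=0.
\end{gather*}
The new generators agree with the old ones modulo $\rad^2A$, so they still generate $A$. We obtain a surjection $\Lambda_{\rm thick}\to A$, which is an isomorphism by \eqref{eq:83}.
\end{proof}

\subsection{The centre}

\begin{corollary}\label{cor:centre}
$\CC_{p_+,p_-}$ is the module category of a graded symmetric algebra whose centre has dimension $\frac12(3p_+-1)(3p_--1)$. This is also the dimension of the space of vacuum torus conformal blocks of $\W_{p_+,p_-}$.
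\end{corollary}
\begin{proof}
Grade $\Lambda_{\rm thick}$ by path length. Define a linear form $\operatorname{tr}$, vanishing in degrees below four, by
\[
\operatorname{tr}\omega_0=1,\qquad\operatorname{tr}(\omega_x\omega_y\ep_k)=\begin{cases}1&k=1,2,\\-1&k=3,4.\end{cases}
\]
To see that it is symmetric, it suffices to pair an arrow with an element of degree three in the opposite direction. For $x_i$ and $y_i$, the sign from anticommutation cancels the sign in the definition. For $u_k$ and $v_k$, use $u_kv_k\omega_x=\omega_xu_kv_k=\omega_x\omega_y\ep_k$ and $v_k\omega_xu_k=\omega_0$. By Proposition~\ref{prop:Na}, the minimal left ideals are the lines spanned by the five elements on which $\operatorname{tr}$ was defined. So the form is non-degenerate.

The centre lies in $\bigoplus_k\ep_k\Lambda_{\rm thick}\ep_k$, hence in even degrees. It has dimension one in degree zero and five in degree four. By \eqref{eq:rel} and \eqref{eq:span}, a degree two element
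\[
\nu\,v_1u_1+\sum_{k=1}^4(a_k\omega_x+b_k\omega_y)\ep_k
\]
is central if and only if $a_{\tau(k)}=a_k$, $b_{\sigma(k)}=b_k$ and $a_1+b_1=2\nu=-(a_2+b_2)$. These conditions leave three parameters, so the centre has dimension nine.

Similarly $\Lambda_{\rm thin}$ is symmetric, with $\operatorname{tr}(\omega_x\ep_1)=-\operatorname{tr}(\omega_x\ep_2)=1$, and its centre has dimension three. The total is
\[
\tfrac92(p_+-1)(p_--1)+3(p_++p_--2)+2=\tfrac12(3p_+-1)(3p_--1).
\]
Gui and Zhang \cite{GZ} prove that if the module category of an $\mathbb N$-graded $C_2$-cofinite vertex operator algebra is $A$-mod, then its vacuum torus conformal blocks form a space isomorphic to that of the symmetric linear forms on $A$. For a symmetric algebra, this space has the dimension of the centre.
\end{proof}

\section{Projective Virasoro modules}\label{sec:Vir}

The last result, conjectured in \cite{MS2}, needs only Propositions \ref{prop:simple} and \ref{prop:ind} and the finiteness of $\CC$.

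\begin{thm}\label{thm:O0}
The category $\mathcal O^0$ has enough projective objects.
\end{thm}
\begin{proof}
We first show that the length of $M\in\mathcal O^0$ is at most the length of the $\W$-module $\F(M)$. Write $\W=\K_{1,1}\oplus\W'$ as a Virasoro module, so that $\F(M)=M\oplus(\W'\boxtimes M)$ functorially in $M$. For a submodule $M'\subset M$, the image of $\F(M')\to\F(M)$ is a $\W$-submodule which meets $M$ exactly in $M'$. So a strictly increasing chain in $M$ gives one in $\F(M)$.

Fix a simple object $S$, and let $M\in\mathcal O^0$ have top $S$. Every simple $\W$-module $\X$ is semisimple over the Virasoro algebra. Therefore
\[
\Hom_\W(\F(M),\X)\simeq\Hom_{\mathrm{Vir}}(M,\X)\simeq\Hom_{\mathrm{Vir}}(S,\X).
\]
Thus the top of $\F(M)$ depends only on $S$, and $\F(M)$ is a quotient of a projective object of $\CC$ depending only on $S$. It follows that the objects of $\mathcal O^0$ with top $S$ have bounded length. Choose one, $P$, of maximal length.

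Let $N\to P$ be a surjection in $\mathcal O^0$, and let $N'\subset N$ be minimal among the submodules mapping onto $P$. Then $N'\in\mathcal O^0$. By minimality, the kernel of $N'\to P$ lies in the radical of $N'$, so $N'$ has top $S$. By the choice of $P$, the map $N'\to P$ is an isomorphism. Hence every surjection onto $P$ splits, and $P$ is a projective cover of $S$. Since all objects have finite length, $\mathcal O^0$ has enough projectives.
\end{proof}

\end{document}
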